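\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mv}{\mathfrak m}

\begin{document}

\title[Approximate counting for graphs with an excluded minor]{Boundary conditions and approximate counting\\ for graphs with an excluded minor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show how to approximate the partition function of a ferromagnet on a surface, coupled along its boundary to an arbitrary one-dimensional system. This gives a fully polynomial randomized approximation scheme for \#BIS, and for the ferromagnetic Ising model with arbitrary local fields, on every proper minor-closed class of graphs.
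\end{abstract}

\maketitle

\section{Introduction}

A two-spin system on a graph $G=(V,E)$ is given by non-negative rational functions $\psi_v$ on $\{0,1\}$ and $\psi_{uv}$ on $\{0,1\}^2$. Its partition function is
\begin{equation}\label{Z eq}
Z=\sum_{\sigma\in\{0,1\}^V}\ \prod_{v\in V}\psi_v(\sigma_v)\prod_{uv\in E}\psi_{uv}(\sigma_u,\sigma_v).
\end{equation}
The system is {\em ferromagnetic} if $\psi_{uv}(0,0)\psi_{uv}(1,1)\geq\psi_{uv}(0,1)\psi_{uv}(1,0)$ for every edge. One example is the ferromagnetic Ising model with local fields. Another, after reversing the spins on one side, is the count of independent sets in a bipartite graph, known as \#BIS. We consider the problem of approximating $Z$.

For the Ising model with fields of a single sign, Jerrum and Sinclair \cite{JS} gave a fully polynomial randomized approximation scheme (FPRAS). With fields of both signs the problem is equivalent to \#BIS \cite{GJ}, whose approximability has been a central question in the subject since \cite{DGGJ}. Bounding the degree does not make it easier \cite{CGGGJSV}. For general graphs, Liu and Yin \cite{LY} recently obtained the running time $\exp(\widetilde O(n^{1/3}))$.

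It is natural to ask whether a topological restriction on $G$ helps. Exact counting remains \#P-hard for planar bipartite graphs \cite{Va}. Without bipartiteness, the planar hard-core model at large activity is NP-hard to approximate \cite{GJM}; see \cite{GZ} for further results on planar spin systems. Approximation algorithms are available under additional hypotheses on the weights, such as strong spatial mixing on apex-minor-free graphs \cite{YZ}, low temperature on lattices \cite{HPR}, or suitable random fields \cite{EEGP, HLPRW}.

Our main result, Theorem \ref{main theorem}, is an FPRAS for all ferromagnetic two-spin systems on any proper minor-closed class of graphs. The weights are part of the input, and there is no condition on degrees, temperature or fields. Deletion and contraction of an edge can both be expressed by ferromagnetic weights, so minor-closed classes are the natural setting for the problem. The only one left out is the class of all graphs.

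By the Robertson--Seymour structure theorem \cite{RS}, a graph with an excluded minor is assembled from graphs on surfaces, with non-planar strips called {\em vortices} attached along some faces. In counting problems vortices are a real obstruction. For instance, perfect matchings can be counted exactly in polynomial time on any fixed surface, but vortices make the problem \#P-hard \cite{CX, TW}. We handle them in Theorem \ref{boundary theorem}, where the boundary of a ferromagnet is coupled to any non-negative product of transfer matrices, ferromagnetic or not. That theorem reduces the partition function to boundary conditions with a bounded number of sign changes. It is used twice, first to sweep across the surface and then to attach the vortices.

Several ingredients come from earlier work. The exchange of clusters between two configurations appears in \cite{RMC, Sh}. Learning the weights of auxiliary sectors is an idea of Jerrum, Sinclair and Vigoda \cite{JSV}. The passage from an inequality for additive functions to a spectral gap, using many copies and the Hoeffding decomposition, is adapted from the FPRAS for perfect matchings in general graphs \cite{OAI}; see also \cite{LM}. The reuse of stored samples for exponentially many queries follows the FPRAS for finite automata \cite{ACJR}. The steps specific to our problem are the decomposition in Lemma \ref{tree lemma} and the inequality in Lemma \ref{additive lemma}.

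Section \ref{background section} fixes conventions and recalls the cluster exchange. The decomposition of a configuration along its boundary is constructed in section \ref{cluster section}, and it is turned into an algorithm in section \ref{sector section}. Surfaces, vortices and general minor-closed classes are treated in section \ref{minor section}.

\section{Background on spin systems}\label{background section}

Given an input of length $L$ and $0<\eps\leq 1/2$, an FPRAS runs in time polynomial in $L$ and $1/\eps$, and with probability at least $3/4$ returns $Z$ up to a factor $e^{\pm\eps}$. Taking medians makes the failure probability exponentially small. Fixing a spin gives another ferromagnetic system on the same graph. Therefore when $Z>0$ an FPRAS also yields a polynomial-time sampler for the Gibbs measure, with total variation error $\eps$ \cite{JVV}. As usual, estimates are rounded to polynomially many bits, rational coins are simulated with exponentially small error, and a procedure exceeding its time bound is stopped.

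Zero weights are easily removed. Note that $Z$ is either $0$ or at least $2^{-L}$. Put $\kappa=\eps 2^{-cL}$ with $c$ a large constant. Replace each vanishing $\psi_{uv}(0,1)$ or $\psi_{uv}(1,0)$ by $\kappa^3$, and every other vanishing weight by $\kappa$. The system stays ferromagnetic and $Z$ changes by at most $\kappa 2^{O(L)}$, so it suffices to approximate the new system. Up to a constant factor, its weight is
\begin{equation}\label{weight eq}
w(\sigma)=\prod_v\lambda_v^{\sigma_v}\prod_{uv}\gamma_{uv}^{\sigma_u\sigma_v},\qquad \lambda_v>0,\quad \gamma_{uv}\geq 1,
\end{equation}
with rational parameters. Edges with $\gamma_{uv}=1$ may be added freely.

Let $H$ be a graph with a weight (\ref{weight eq}) and with $k$ distinguished vertices, the {\em terminals}, identified with $[k]=\{1,\ldots,k\}$. For a {\em pattern} $\xi\in\{0,1\}^k$, let $Z_\xi$ be the total weight of the configurations equal to $\xi$ on the terminals, and let $\mu_\xi$ be the corresponding probability measure. For a spin $s$ we write $\bar s=1-s$, and $Z_s,\mu_s$ refer to the constant pattern $s$.

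Given configurations $\sigma,\rho$ and a set $W\subset[k]$, the {\em exchange along $W$} is the following random operation. Let $D=\{v:\sigma_v\neq\rho_v\}$. Each edge $uv$ with $u,v\in D$ and $\sigma_u=\sigma_v$ is independently declared open with probability $1-1/\gamma_{uv}$. Let $\Delta$ consist of $W\cap D$ and all vertices joined to it by open paths. If $\Delta$ contains a terminal outside $W$, the exchange {\em fails}. Otherwise the values of $\sigma$ and $\rho$ on $\Delta$ are interchanged, giving a pair $\sigma',\rho'$. Thus the terminal spins are interchanged on $W$ and preserved off $W$. Denote the probability of this outcome by $p_W(\sigma,\rho;\sigma',\rho')$.

\begin{lemma}\label{exchange lemma}
{\rm (1)} $w(\sigma)w(\rho)\,p_W(\sigma,\rho;\sigma',\rho')=w(\sigma')w(\rho')\,p_W(\sigma',\rho';\sigma,\rho)$.

{\rm (2)} If there is a spin $t$ such that $\sigma=t$ on $W$ and $\rho=t$ on $[k]\smallsetminus W$, then the exchange along $W$ cannot fail.
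\end{lemma}

{\em Proof.} An edge $uv$ inside $D$ contributes $\gamma_{uv}$ to $w(\sigma)w(\rho)$ if $\sigma_u=\sigma_v$, and $1$ otherwise. All other factors depend only on $\sigma+\rho$. So if $O$ is a possible set of open edges, then $w(\sigma)w(\rho)$ times the probability of $O$ equals a function of $\sigma+\rho$ times $\prod_{e\in O}(\gamma_e-1)$. Interchanging the values on $\Delta$ is an involution on the triples $(\sigma,\rho,O)$ which preserves $\sigma+\rho$, $O$ and $\Delta$. This proves (1). In (2) one has $\sigma=t$ on $\Delta$, while $\sigma=\bar t$ at every terminal in $D\smallsetminus W$. \qed

\section{Clusters and boundary conditions}\label{cluster section}

A {\em cluster} of a configuration $\sigma$ is a maximal connected set of vertices of equal spin. For a spin $s$ and $X\subset[k]$, let $C_\sigma(s,X)$ be the union of the clusters of spin $s$ which meet $X$. The pair $(s,X)$ is {\em closed} if $C_\sigma(s,X)$ contains no terminal outside $X$. In this case $(s,[k]\smallsetminus X)$ is closed as well.

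To {\em extract} $(s,X)$ from $\sigma$ means to draw a fresh $\rho$ from $\mu_{\bar s}$ and perform the exchange along $X$. We call $\rho'$ the {\em extract} and $\sigma'$ the {\em remainder}. Here $\Delta$ is grown inside $C_\sigma(s,X)$, through vertices where $\rho=\bar s$. Consequently the remainder differs from $\sigma$ only within $C_\sigma(s,X)$, and the law of the extract depends on $\sigma$ only through the set $C_\sigma(s,X)$. The extraction of a closed pair cannot fail.

\begin{defi}
A {\em splitting} of a closed pair $(s,X)$ is a list of closed pairs $(s_1,W_1),\ldots,(s_\ell,W_\ell)$ with the following properties. The sets $W_j$ partition $X$, and the pairs with $s_j=s$ come first. Moreover, if $W^*$ is the union of the $W_j$ with $s_j=\bar s$, then no edge joins $C_\sigma(\bar s,W^*)$ to $C_\sigma(s,[k]\smallsetminus W^*)$.
\end{defi}

There are three basic examples. The pair $(s,X)$ by itself is the {\em trivial} splitting. Any partition into closed pairs of spin $s$ is a splitting. Finally, suppose $H$ lies in a disk with its terminals in order on the boundary, and $X$ is an interval whose endpoints belong to one cluster of spin $s$. This cluster shields $C_\sigma(\bar s,X)$ from the other terminals, so $(\bar s,X)$ by itself is a splitting of the closed pair $(s,X)$.

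\begin{lemma}\label{splitting lemma}
Given a splitting of $(s,X)$ in $\sigma$, put $(s_0,W_0)=(s,[k]\smallsetminus X)$. Extract $(s_0,W_0),\ldots,(s_\ell,W_\ell)$ in turn, each from the previous remainder. When the turn of $(s_j,W_j)$ comes, the set $C(s_j,W_j)$ is the same as in $\sigma$. In particular, none of the extractions fails.
\end{lemma}

{\em Proof.} Earlier extractions do not alter the terminals in $W_j$. It is therefore enough to check that they alter neither $C_\sigma(s_j,W_j)$ nor its neighbors. By induction the altered vertices lie in the sets $C_\sigma(s_i,W_i)$, $i<j$. If $s_i=s_j$, this set consists of other clusters of the same spin, which are not adjacent to $C_\sigma(s_j,W_j)$. Otherwise $s_i=s$ and $s_j=\bar s$, and non-adjacency is part of the definition. \qed

\subsection{Thin boundaries}
Form a graph $H^+$ by adding to $H$ a path $p_1\cdots p_k$, an edge from each $p_i$ to the terminal $i$, and a vertex $p$ adjacent to all the $p_i$. We say that $H$ is {\em $m$-thin} if it is connected and $H^+$ has no $K_{3,m}$ minor. By Euler's formula, the second condition holds with $m=2g+3$ if $H^+$ embeds in a surface of Euler genus $g$. Fix $m$, and set
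\[
b=8m^2+2,\qquad r=m+3.
\]
For $X\subset[k]$, let $\partial X$ be the set of $1\leq i<k$ such that exactly one of $i,i+1$ lies in $X$. The quantity $|\partial X|$ is subadditive under unions, intersections and differences.

\begin{lemma}\label{tree lemma}
Let $H$ be $m$-thin, let $\sigma$ be a configuration, and let $I\subset[k]$ with $|I|\geq2$. There is a rooted tree with at most $4k$ nodes, labeled by distinct closed pairs $(s,X)$ with $X\neq\emptyset$ and $|\partial X|\leq b$, such that:

{\rm (1)} the root is $(0,[k])$, and $|X|=1$ at each leaf;

{\rm (2)} the children of each internal node form a splitting of it, of length at most $r$;

{\rm (3)} $|X\cap I|\leq|I|/2$ at each node other than the root.
\end{lemma}

{\em Proof.} Contract every cluster to a vertex, and choose a depth-first spanning tree of the resulting connected graph $\Gamma$. A {\em branch} at a cluster $C$ is a component of the tree with $C$ deleted. A branch is a {\em pocket} if it is also a component of $\Gamma-C$. Thinness has three consequences.

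(a) {\em The set $X$ of terminals in a branch satisfies $|\partial X|<2m$.} Otherwise there are $m$ disjoint edges $p_ip_{i+1}$ with $i\in\partial X$. Each of them is adjacent to the branch, to its complement in $\Gamma$, and to $p$. These three sets are connected, so they give a $K_{3,m}$ minor.

(b) {\em At most $m$ branches at $C$ contain a terminal and are not pockets.} Every edge of $\Gamma$ joins an ancestor to a descendant. So a branch below $C$ which is not a pocket is adjacent to the branch above $C$. If it contains a terminal, it is also adjacent to the path $p_1\cdots p_k$. Since it is adjacent to $C$ too, there are fewer than $m$ such branches below $C$.

(c) {\em For each $j$, fewer than $m$ branches at $C$ contain both a terminal $\leq j$ and a terminal $>j$.} Such branches are adjacent to $C$, to $p_1\cdots p_j$, and to $p_{j+1}\cdots p_k$.

Now re-root the spanning tree at a centroid $C^*$, that is, at a cluster each of whose branches contains at most half of $I$. Let $T_C$ be the set of terminals in $C$ and its descendants. The {\em atoms} at $C$ are the single terminals of $C$, together with the non-empty sets $T_{C'}$ for those children $C'$ whose branch is a pocket. By (a) and (b), the union $X_C$ of the atoms satisfies $|\partial X_C|\leq2m(m+1)$.

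Order the atoms by their least elements, and call a union of consecutive atoms a {\em segment}. By (c), an initial segment is the union of a set $X_C\cap[1,j]$ and fewer than $m$ atoms. So its boundary has size at most $2m(m+1)+1+2m(m-1)=4m^2+1$. Hence $|\partial Y|\leq b$ for every segment $Y$.

Let $c$ be the spin of $C$. The pair $(s,T_C)$ is closed for both values of $s$, and $(\bar c,Y)$ is closed for every segment $Y$ at $C$. Divide $X_C$ into at most three segments $Y_i$. Omitting empty sets, consider the list
\[
(s,T_{C'})\ \text{ for the children $C'$ whose branch is not a pocket, followed by }\ (\bar c,Y_i).
\]
We claim that it is a splitting of $(s,T_C)$. If $c=\bar s$, all spins in the list equal $s$. If $c=s$, then $W^*=X_C$. The set $C_\sigma(\bar s,X_C)$ lies in pockets below $C$. Its neighbors lie in these pockets or in $C$, and none of those clusters has a terminal outside $X_C$. This proves the claim.

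Start with $(0,T_{C^*})$ and apply this splitting recursively. A segment with several atoms is split into two shorter segments, keeping the spin. A single atom is either a terminal, which becomes a leaf, or a set $T_{C'}$, to which the recursion applies.

At the root, take $Y_1$ to be the longest initial segment containing at most half of $I$, take $Y_2$ to be the next atom, and let $Y_3$ be the rest. The choice of $C^*$ and the assumption $|I|\geq2$ then give (3).

If a label occurs twice, one occurrence is a descendant of the other, and we replace the larger subtree by the smaller one. The sets $X$ form a laminar family of non-empty subsets of $[k]$, so at most $4k$ nodes remain. \qed

\section{Boundary weights and a Markov chain on sectors}\label{sector section}

Throughout this section $H$ is $m$-thin. A {\em boundary weight} consists of finite sets $Q_0,\ldots,Q_k$ and non-negative rational functions $a_i$ on $Q_{i-1}\times\{0,1\}\times Q_i$, given as tables. The quantity to be approximated is
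\begin{equation}\label{boundary eq}
Z(H,a)=\sum_\sigma\ \sum_{q_0,\ldots,q_k}w(\sigma)\prod_{i=1}^k a_i(q_{i-1},\sigma_i,q_i).
\end{equation}
We assume $Z(H,a)>0$. As in section \ref{background section}, we may then assume that all $a_i$ are positive. The degrees of the polynomial bounds below depend only on $m$.

\subsection{Sectors and reactions}
A {\em change} in a word $\omega\in\{0,1,*\}^k$ is a position $i<k$ with $\omega_i\neq\omega_{i+1}$. A {\em sector} $\alpha$ is a word $\omega$ with at most $3b$ changes, together with prescribed values of the indices $q_{i-1}$ and $q_j$ for each maximal interval $[i,j]$ of stars. An element $x$ of the sector consists of a configuration $\sigma$ agreeing with $\omega$ at the unstarred terminals, and of values of the indices $q_i$ between consecutive stars. Its weight is
\[
w(x)=w(\sigma)\prod_{i:\,\omega_i=*}a_i(q_{i-1},\sigma_i,q_i).
\]
Write $Z_\alpha$ for the total weight and $\mu_\alpha$ for the normalized measure. Then $Z(H,a)$ is the sum of $Z_\alpha$ over the sectors whose word consists entirely of stars.

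Order the sectors by the number of stars, then by the number of changes, breaking ties arbitrarily. A sector with at most one star is {\em basic}. Its measure is a mixture of at most two measures $\mu_\xi$. Denote by $\omega|(s,X)$ the word equal to $\omega$ on $X$ and to $\bar s$ elsewhere.

\begin{defi}
A {\em reaction} $R$ consists of an input sector $\alpha$ with word $\omega$, a list of pairs $(s_1,W_1),\ldots,(s_\ell,W_\ell)$ with $1\leq\ell\leq r$, and output sectors $\alpha_1,\ldots,\alpha_\ell$ with words $\omega|(s_j,W_j)$. The sets $W_j$ are required to be disjoint, to cover the stars of $\omega$, and to satisfy $|\partial W_j|\leq b$. An index $q_i$ prescribed by several of these sectors must receive the same value in each.
\end{defi}

The numbers of sectors and of reactions are bounded by a polynomial $N$ in the input length.

A reaction can be run in two directions. The {\em forward} run starts from an element $x$ of $\alpha$, and fails unless its indices agree with those prescribed by the outputs. It then extracts the pairs $(s_j,W_j)$ in turn, failing if an extraction fails. The $j$th extract, with the indices inherited from $x$, is an element $y_j$ of $\alpha_j$. The last remainder is discarded. Its pattern $\xi_R$ depends only on $R$, and has at most
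\[
K=(r+3)b
\]
changes. Let $F_R(x,y)$ be the probability of obtaining $y=(y_1,\ldots,y_\ell)$.

The {\em backward} run starts from $y$ and draws a configuration from $\mu_{\xi_R}$. It exchanges this configuration with $y_\ell$ along $W_\ell$, then with $y_{\ell-1}$ along $W_{\ell-1}$, and so on. The result, with the indices collected from $y$, is an element $x$ of $\alpha$. Let $B_R(y,x)$ be its probability. By Lemma \ref{exchange lemma}(2) the backward run never fails. Applying Lemma \ref{exchange lemma}(1) to each exchange and summing over the configurations that are not recorded gives
\begin{equation}\label{balance eq}
w(x)F_R(x,y)=z_R\,w(y_1)\cdots w(y_\ell)\,B_R(y,x),\qquad z_R=\frac{Z_{\xi_R}}{Z_{\bar s_1}\cdots Z_{\bar s_\ell}}.
\end{equation}
Let $p_R$ be the probability that the forward run succeeds when $x$ has law $\mu_\alpha$. Summing (\ref{balance eq}),
\begin{equation}\label{product eq}
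p_R\,Z_\alpha=z_R\,Z_{\alpha_1}\cdots Z_{\alpha_\ell}.
\end{equation}

\subsection{An inequality for additive functions}
The next lemma says that a quantity which is nearly conserved by all reactions, and is small on the basic sectors, is small on every sector.

\begin{lemma}\label{additive lemma}
Let $\nu$ be a sector which is not basic.

{\rm (1)} For every element $x$ of $\nu$ there is a reaction with input $\nu$ and outputs $<\nu$ whose forward run from $x$ cannot fail.

{\rm (2)} Let $f^0_\nu$ be a real function on $\nu$, and let $f^0_\alpha,\ldots,f^r_\alpha$ be real functions on each sector $\alpha<\nu$. Let $\mathcal E$ be the largest of the numbers $\E_{\mu_\alpha}(f^0_\alpha)^2$ for basic $\alpha$, and of the numbers
\begin{equation}\label{energy eq}
\sum_{x,y}\mu_\alpha(x)F_R(x,y)\Big(f^0_\alpha(x)-\sum_{j=1}^\ell f^{t_j}_{\alpha_j}(y_j)\Big)^2,
\end{equation}
where $R$ has input $\alpha\leq\nu$ and outputs $<\nu$, and $t_1,\ldots,t_\ell\in\{1,\ldots,r\}$ are distinct. Then $\E_{\mu_\nu}(f^0_\nu)^2\leq P\mathcal E$, where $P$ is a polynomial in the input length.
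\end{lemma}

{\em Proof.} Let $\omega$ be the word of $\nu$. If it has more than $2b$ changes, let $I$ be the set of changes. Otherwise let $I$ be the set of stars. For each element $x$ of $\nu$ choose a tree as in Lemma \ref{tree lemma}.

Consider a node $(s,X)$ other than the root. In the first case, $\omega|(s,X)$ has at most $|I|/2+b<|I|$ changes and no more stars than $\omega$. In the second case it has fewer stars and at most $3b$ changes. So this word, with indices prescribed by $x$, defines a sector smaller than $\nu$. The sectors at the leaves are basic. Each splitting in the tree defines a reaction, and Lemma \ref{splitting lemma} applied at the root proves (1).

For (2) we first compare measures. Fix a pair $(s,X)$ and a sector $\alpha$ with word $\omega|(s,X)$, whose prescribed indices are compatible with those of $\nu$. Draw $x$ from $\mu_\nu$. If its indices agree with those prescribed by $\alpha$, extract $(s,[k]\smallsetminus X)$. On success the remainder, with its inherited indices, is an element $x'$ of $\alpha$. We claim that for every element $u$ of $\alpha$,
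\begin{equation}\label{domination eq}
\Pr(x'\text{ is defined and equals }u)\leq\mu_\alpha(u).
\end{equation}
Indeed, let $u'$ denote the extract, together with the indices and factors $a_i$ belonging to the stars outside $X$. Every index shared by $u$ and $u'$ is prescribed, so the possible pairs $(u,u')$ form a product set. By Lemma \ref{exchange lemma}(2), the reverse exchange never fails on this set. By Lemma \ref{exchange lemma}(1), the probability of $(u,u')$ is therefore $w(u)w(u')/(Z_\nu Z_{\bar s})$. So the left side of (\ref{domination eq}) is proportional to $w(u)$. Its total mass is at most $1$, which proves the claim.

Now fix $x$, and let $n=(s,X)$ be a node of its tree, with sector $\alpha$. Put
\[
\Psi_n=\E\big[f^0_\alpha(x')\mid x\big],
\]
with $x'$ as above. At the root $x'=x$, so $\Psi_n=f^0_\nu(x)$. If $n$ is the $j$th child of its parent, also put
\[
\Phi_n=\E\big[f^j_\alpha(y)\mid x\big],
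\]
where $y$ is the extract of $(s,X)$ taken directly from $x$. There is a telescoping identity
\begin{equation}\label{telescope eq}
f^0_\nu(x)=\sum_{n\text{ internal}}\Big(\Psi_n-\sum_{n'\text{ child of }n}\Phi_{n'}\Big)-\sum_{n\neq\text{root}}(\Psi_n-\Phi_n)+\sum_{n\text{ leaf}}\Psi_n.
\end{equation}

Let $R$ be the reaction at an internal node $n$, and run it forward from $x'$. By Lemma \ref{splitting lemma} the run cannot fail. By the same lemma, given $x$, each $y_j$ has the same law as the extract taken directly from $x$. Hence the term of $n$ in the first sum equals
\[
\E\Big[f^0_\alpha(x')-\sum_j f^j_{\alpha_j}(y_j)\ \Big|\ x\Big].
\]
The terms of the second sum have the same form, for the trivial splitting and the appropriate superscript.

The {\em type} of a term records the pair $(s,X)$, its sector, and, in the first two sums, the reaction and the superscripts. There are polynomially many types, and no type occurs twice in (\ref{telescope eq}). Regard the term of a given type as a function of $x$, equal to zero when that type does not occur. By Jensen's inequality and (\ref{domination eq}), its mean square under $\mu_\nu$ is at most $\mathcal E$. Since (\ref{telescope eq}) has at most $8k$ terms, the Cauchy--Schwarz inequality gives (2). \qed

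{\bf Remark.} Each $x'$ is obtained from the original element $x$ by a single exchange. Passing a configuration down the tree instead would require adding up bounds like (\ref{domination eq}) over all routes to a given sector, and their number is not polynomial.

\subsection{The Markov chain}
Fix a sector $\nu$ and a polynomially bounded $A\geq1$. Suppose that for all $\alpha\leq\nu$ we are given numbers $\widetilde Z_\alpha$ with $A^{-1}\leq\widetilde Z_\alpha/Z_\alpha\leq A$. A {\em slot} for $\alpha$ is either empty, denoted $\circ$, or holds an element $x$ of $\alpha$. Its law is
\begin{equation}\label{slot eq}
\pi_\alpha(\circ)=\frac{\widetilde Z_\alpha}{\widetilde Z_\alpha+Z_\alpha},\qquad\pi_\alpha(x)=\frac{w(x)}{\widetilde Z_\alpha+Z_\alpha}.
\end{equation}
The probabilities of being empty and of being occupied are both at least $1/(2A)$. For each $\alpha\leq\nu$ take $r+1$ blocks of $M$ slots, with the blocks numbered $0,\ldots,r$. Let $\pi$ be the product measure on all slots. There are two kinds of {\em moves}.

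(1) A given slot of a basic sector $\alpha$ is resampled from $\pi_\alpha$.

(2) A reaction $R$ acts on given distinct slots, one for its input and one for each output. Set $\theta=\widetilde Z_\alpha/(z_R\widetilde Z_{\alpha_1}\cdots\widetilde Z_{\alpha_\ell})$. If the input slot is occupied and the output slots are empty, then with probability $\min(1,\theta)$ run $R$ forward. On success, empty the input slot and fill the output slots. If the input slot is empty and the output slots are occupied, then with probability $\min(1,1/\theta)$ run $R$ backward, filling the input slot and emptying the others. In all remaining cases nothing changes.

Each move is reversible with respect to $\pi$, by (\ref{balance eq}). By (\ref{product eq}), $\theta\geq A^{-r-1}$. At each step the chain stays still with probability $1/2$, and otherwise performs a uniformly chosen move.

\begin{lemma}\label{gap lemma}
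For a suitable polynomial $M$, the spectral gap of this chain is bounded below by an inverse polynomial.
\end{lemma}

{\em Proof.} Let $U=(U_i)$ have law $\pi$, and let $U'$ be the result of applying a move $\mv$. Put $\mathcal D_\mv(\varphi)=\frac12\E(\varphi(U)-\varphi(U'))^2$. This is a non-negative quadratic form, bounded by $2\|\varphi\|^2$. By Jensen's inequality, averaging $\varphi$ over slots not used by $\mv$ does not increase it. There are polynomially many moves, so it suffices to bound $\Var\varphi$ by a polynomial times $\mathcal D(\varphi)=\sum_\mv\mathcal D_\mv(\varphi)$.

Number the slots so that larger sectors come first. Let $\varphi=\sum_S\varphi_S$ be the Hoeffding decomposition \cite{ES}: the function $\varphi_S$ depends only on the slots in $S$, and has mean zero in each of them. The summands are orthogonal, so
\[
\Var\varphi=\sum_i v_i,\qquad v_i=\sum_{\max S=i}\|\varphi_S\|^2.
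\]
If the slot $i$ is basic, then $v_i\leq\sum_{S\ni i}\|\varphi_S\|^2=\mathcal D_\mv(\varphi)$, where $\mv$ resamples $i$.

Suppose the sector $\beta$ of the slot $i$ is not basic. From every block of every sector $\alpha<\beta$ choose one slot, uniformly and independently. Let $T_i$ consist of $i$ and the chosen slots, all of which come after $i$. Write $S_{\geq i}=\{j\in S:j\geq i\}$, and for $j\in T_i$ put
\[
h_j=\sum_{S:\ S_{\geq i}=\{j\}}\varphi_S.
\]
Then $v_i=\|h_i\|^2$. With the slots before $i$ fixed, $h_j$ is a function of $U_j$ alone, with mean zero. Apply Lemma \ref{additive lemma}(2) to $f^0_\beta=h_i-h_i(\circ)$ and $f^t_\alpha=h_j-h_j(\circ)$, where $j$ is the slot chosen in block $t$ of $\alpha$.

The conditional variance of $h_i$ is at most $\E_{\mu_\beta}(f^0_\beta)^2$. Each number in the definition of $\mathcal E$ corresponds to a move $\mv$ whose set of slots $J(\mv)$ lies in $T_i$. By the bounds on (\ref{slot eq}) and on $\theta$, this number is at most $(2A)^{2r+2}$ times the conditional Dirichlet form of $\sum_{j\in J(\mv)}h_j$. Averaging over the slots before $i$,
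\begin{equation}\label{vi eq}
v_i\leq P\,(2A)^{2r+2}\sum_{\mv:\ J(\mv)\subset T_i}\mathcal D_\mv\Big(\sum_{j\in J(\mv)}h_j\Big).
\end{equation}
The number of moves in this sum is bounded by a polynomial independent of $M$.

For $J=J(\mv)$ one has
\[
\E[\varphi\mid U_{<i},U_J]=\E[\varphi\mid U_{<i}]+\sum_{j\in J}h_j+\sum_{S:\ S_{\geq i}\subset J,\ |S_{\geq i}|\geq2}\varphi_S.
\]
The move does not affect the first term on the right. Let $\mathcal R_i$ be the family of sets $S$ with $S_{\geq i}\subset T_i$ and $2\leq|S_{\geq i}|\leq r+1$. It follows that
\[
\mathcal D_\mv\Big(\sum_{j\in J}h_j\Big)\leq2\mathcal D_\mv(\varphi)+4\sum_{S\in\mathcal R_i}\|\varphi_S\|^2.
\]
Together with (\ref{vi eq}) this gives
\begin{equation}\label{vi2 eq}
v_i\leq P'\Big(\mathcal D(\varphi)+\sum_{S\in\mathcal R_i}\|\varphi_S\|^2\Big),
\end{equation}
where the polynomial $P'\geq1$ does not depend on $M$. For basic slots (\ref{vi2 eq}) holds with $\mathcal R_i$ empty.

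Fix $S$. At most $r$ slots $i\in S$ satisfy $2\leq|S_{\geq i}|\leq r+1$. For each of them, $S\in\mathcal R_i$ requires a specified slot to be chosen, which has probability at most $1/M$. For $i\notin S$ two specified slots must be chosen, which has probability at most $1/M^2$. There are at most $(r+1)NM$ slots, so
\[
\sum_i\Pr(S\in\mathcal R_i)\leq2(r+1)N/M.
\]
Take $M\geq4(r+1)NP'$. Averaging (\ref{vi2 eq}) over the choices and summing over $i$ yields
\[
\Var\varphi\leq(r+1)NMP'\,\mathcal D(\varphi)+\tfrac12\Var\varphi,
\]
as required. \qed

\begin{theorem}\label{boundary theorem}
For each $m$ there are a constant $K$, a polynomial $T$ in the input length and $1/\eps$, and a randomized polynomial-time algorithm with the following property. Its input is an $m$-thin graph $H$ with a weight {\rm (\ref{weight eq})}, a boundary weight $a$ with $Z(H,a)>0$, and $\eps$. For each pattern $\xi$ with at most $K$ changes, it is also supplied with an approximation of $Z_\xi$ within $e^{\pm\delta}$, and with $T$ independent samples whose law is within $\delta$ of $\mu_\xi$ in total variation, where $\delta=T^{-2}$. With probability at least $3/4$, over the samples and its own coins, it returns $Z(H,a)$ within $e^{\pm\eps}$.
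\end{theorem}

{\em Proof of Theorem \ref{boundary theorem}.} We estimate every $Z_\nu$ within $e^{\pm\eps}$, in increasing order. For basic sectors the supplied numbers suffice. Let $\nu$ be any other sector. For $\alpha<\nu$, let $\widetilde Z_\alpha$ be the estimate already found. Define $\widetilde Z_\nu$ to be the maximum of $z_R\prod_j\widetilde Z_{\alpha_j}$ over the reactions with input $\nu$ and smaller outputs, using the supplied approximation of $z_R$. By Lemma \ref{additive lemma}(1), one of these reactions has $p_R\geq1/N$. So (\ref{product eq}) shows that $\widetilde Z_\nu$ is within a factor $A=2^{r+1}N$ of $Z_\nu$.

Start the chain with all slots empty. The logarithm of the reciprocal of the probability of this state is polynomial, so by Lemma \ref{gap lemma} the chain mixes in polynomial time. Independent runs then estimate both $\pi_\nu(\circ)$ and $1-\pi_\nu(\circ)$ to any inverse polynomial relative error, with failure probability at most $1/(8N)$. Their ratio is $\widetilde Z_\nu/Z_\nu$, which gives the required estimate.

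This describes an ideal algorithm, whose moves use the exact $Z_\xi$ and $\mu_\xi$. It makes polynomially many moves, each using a bounded number of samples. Substituting the supplied data changes the law of a move by $O(\delta)$. For $T$ large enough, the actual and ideal algorithms can be coupled to agree with probability at least $7/8$. \qed

\section{Approximate counting for graphs with an excluded minor}\label{minor section}

\subsection{Graphs on a surface}
We first use Theorem \ref{boundary theorem} to add the vertices of an embedded graph one at a time.

\begin{lemma}\label{surface lemma}
For each $g$ there is an FPRAS for ferromagnetic two-spin systems on graphs given with an embedding in a surface of Euler genus at most $g$.
\end{lemma}

{\em Proof.} Assume that $G$ is connected and has a weight (\ref{weight eq}). Order its vertices so that each set $\{v_{t+1},\ldots,v_n\}$ is connected. Let $H_t$ be the graph induced on $v_1,\ldots,v_t$, together with the edges leaving this set, each ending at its own new terminal with $\lambda=1$.

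For $0<t<n$, contract a spanning tree of the remaining vertices to a point $z$ and delete the resulting loops. Number the terminals in the cyclic order of their edges around $z$, and join consecutive terminals by edges with $\gamma=1$. Then $H_t$ is connected. All the new vertices and edges of $H_t^+$ can be drawn in a small disk around $z$, so $H_t$ is $(2g+3)$-thin.

Write $Z^t_\tau$ and $\mu^t_\tau$ for the partition function and measure of $H_t$ with pattern $\tau$. Then $Z^0=1$, $Z^n=Z$, and
\begin{equation}\label{recursion eq}
Z^t_\tau=\sum_{s=0,1}c_t(\tau,s)\,Z^{t-1}_{\tau^s}.
\end{equation}
Here $\tau^s$ equals $s$ on the edges leading to $v_t$ and agrees with $\tau$ elsewhere. The factor $c_t$ is the weight of $v_t$ and of its edges to terminals.

A {\em table} at level $t$ is a deterministic procedure which returns $Z^t_\tau$ within $e^{\pm1/n}$ for every $\tau$. Suppose tables are available at all levels below $t$. Given $\tau$, choose the spins of $v_t,\ldots,v_1$ in turn, with probabilities proportional to the tabulated summands of (\ref{recursion eq}). The probability $p(\sigma)$ of the outcome is known exactly, and is within $e^{\pm2}$ of $\mu^t_\tau(\sigma)$. Thus $w(\sigma)/p(\sigma)$ has mean $Z^t_\tau$, and is always within $e^{\pm2}$ of it. Averaging gives an estimate $\widehat Z$ with any inverse polynomial relative error. Accepting $\sigma$ with probability $w(\sigma)/(16\widehat Zp(\sigma))$ gives an exact sample from $\mu^t_\tau$, and each trial is accepted with probability at least $1/32$.

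For $t<n$ this produces the data required by Theorem \ref{boundary theorem} for $H_t$ with $\eps=1/n$. Store the estimates, together with $O(k+\log n)$ independent copies of the samples and coins needed for one run, where $k$ is the number of terminals. To evaluate the table at $\tau$, take each $Q_i$ to be a single point and $a_i$ to be the indicator of $\sigma_i=\tau_i$. Run the algorithm on each stored copy and return the median. By the Chernoff bound and a union bound over the $2^k$ patterns, the whole construction gives a table at level $t$ with probability at least $1-1/(8n)$.

Evaluating this table uses only its stored data, and makes no calls to lower tables. So one polynomial bounds the evaluation time at all levels, and the total time is polynomial. At level $n$ the averaging step estimates $Z$. \qed

\subsection{Vortices}
An {\em $h$-near-embedding} of a graph expresses it as the union of a graph $G_0$ and at most $h$ pairwise disjoint graphs, the {\em vortices}. The graph $G_0$ is drawn in a surface of Euler genus at most $h$. Each vortex is assigned a disk, and the interiors of these disks are disjoint from each other and from $G_0$. A vortex meets $G_0$ exactly in the vertices on the boundary of its disk. It has a path decomposition with bags of size at most $h$, indexed by these vertices in their order around the disk, with each such vertex belonging to its own bag.

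\begin{theorem}\label{vortex theorem}
Fix $h$. Consider an $h$-near-embedded graph with bags $B_1,\ldots,B_k$, a ferromagnetic system with weight $w$ on $G_0$, and arbitrary non-negative rational functions $\chi_i$ on $\{0,1\}^{B_i}$. There is an FPRAS for
\begin{equation}\label{vortex eq}
\sum_\sigma w(\sigma|_{G_0})\prod_{i=1}^k\chi_i(\sigma|_{B_i}).
\end{equation}
\end{theorem}

{\em Proof.} As in section \ref{background section}, assume that all weights are positive. List the vertices on the disks in order, one disk after another, and take them as the terminals. With the matching numbering, $B_1,\ldots,B_k$ is a path decomposition of the union of the vortices, and $i\in B_i$.

Components of $G_0$ without terminals contribute factors which are estimated by Lemma \ref{surface lemma}. Remove them and join consecutive terminals by edges with $\gamma=1$, obtaining a connected graph $H$. The new part of $H^+$ can be drawn inside the disks, with one copy of $p$ in each, apart from three edges between consecutive disks. One of these joins two copies of $p$ and is then contracted. So $H^+$ has Euler genus at most $7h$, and $H$ is $(14h+3)$-thin.

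Let $Q_i=\{0,1\}^{B_i}$, with $B_0=\emptyset$. Set $a_i(q_{i-1},s,q_i)=\chi_i(q_i)$ if $q_{i-1}$ and $q_i$ agree on $B_{i-1}\cap B_i$ and $q_i$ gives spin $s$ to the terminal $i$. Set it to zero otherwise. The bags containing any vertex form an interval, so (\ref{vortex eq}) equals $Z(H,a)$.

Fixing a pattern on the terminals gives a ferromagnetic system on a subgraph of $G_0$. Lemma \ref{surface lemma} and the associated sampler therefore supply the data required by Theorem \ref{boundary theorem}. \qed

\subsection{Extension to minor-closed classes}
We use the structure theorem \cite{RS} in the form given in \cite{DKMW}, with the algorithm of \cite{GKR}. Recall that the {\em torso} of a bag in a tree decomposition is the induced subgraph, with each intersection with a neighboring bag made into a clique.

{\sl For every proper minor-closed class $\mathcal G$ there are $h\geq3$ and a polynomial-time algorithm which, given $G\in\mathcal G$, finds a rooted tree decomposition $(V_t)$ with the following data. For each $t$ there is a set $A_t\subset V_t$ of at most $h$ vertices, and an $h$-near-embedding of the torso of $V_t$ with $A_t$ deleted. For each child $t'$ of $t$, the set $(V_t\cap V_{t'})\smallsetminus A_t$ is empty, or lies in a bag of a vortex, or consists of a vertex, the ends of an edge, or the corners of a triangular face of $G_0$.}

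A formulation allowing two consecutive bags of a vortex reduces to this one, by enlarging each bag to include the next. We can now prove the main result.

\begin{theorem}\label{main theorem}
Let $\mathcal G$ be a proper minor-closed class of graphs. There is an FPRAS for the partition function {\rm (\ref{Z eq})} of an arbitrary ferromagnetic two-spin system on a graph in $\mathcal G$. When $Z>0$, the Gibbs measure can be sampled within total variation distance $\eps$ in time polynomial in the input length and $1/\eps$.
\end{theorem}

{\em Proof.} Assume the weight is (\ref{weight eq}), and compute the decomposition above. Let $S_t$ be the intersection of $V_t$ with the bag of its parent, and let $S_t=\emptyset$ at the root. Thus $|S_t|\leq2h$. Assign each vertex and edge of $G$ to the highest bag containing it, and let $w_t$ be the product of the factors assigned to $t$.

A positive function on a Boolean cube is {\em log-supermodular} if all mixed second differences of its logarithm are non-negative. This property is preserved by taking products and by fixing variables. By the four functions theorem \cite{AD} it is also preserved by summing out variables. Working up from the leaves, we construct positive log-supermodular functions $\widetilde N_t$ on $\{0,1\}^{S_t}$ which approximate
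\begin{equation}\label{message eq}
N_t(\eta)=\sum_{\sigma\in\{0,1\}^{V_t}:\ \sigma|_{S_t}=\eta}w_t(\sigma)\prod_{t'\text{ child of }t}\widetilde N_{t'}(\sigma|_{S_{t'}}).
\end{equation}
Note that $N_t$ is itself exactly log-supermodular.

To estimate (\ref{message eq}), enumerate the at most $2^{3h}$ assignments of spins to $S_t\cup A_t$, and substitute each into all factors. The vertices of $S_t\smallsetminus A_t$ may be kept in the near-embedding as free spins, each contributing a factor $2$. Factors supported in a bag of a vortex are absorbed into the functions $\chi_i$. Factors on a vertex or an edge of $G_0$ are of the form (\ref{weight eq}).

The product of the factors on a triangular face can be written as
\[
c\,\prod_i\lambda_i^{x_i}\prod_{i<j}\gamma_{ij}^{x_ix_j}\cdot\zeta^{x_1x_2x_3},\qquad\gamma_{ij}\geq1,\quad\gamma_{ij}\zeta\geq1.
\]
If $\zeta\geq1$, introduce a new spin $z$ by the identity
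\[
\zeta^{x_1x_2x_3}=\sum_{z=0,1}(\zeta-1)^z\prod_i{\bf 1}[z\leq x_i].
\]
If $\zeta<1$, rewrite the product in the variables $1-x_i$. This replaces $\gamma_{ij}$ by $\gamma_{ij}\zeta$ and $\zeta$ by $1/\zeta$, and the same identity applies with $1-z$ in place of $z$. In both cases the new edge functions are ferromagnetic. The new vertex is drawn inside the face. At most $h$ faces contain the disk of a vortex, and for these a bounded number of extra handles suffices.

Theorem \ref{vortex theorem} now gives estimates $\widehat N_t(\eta)$ within $e^{\pm\delta}$ of $N_t(\eta)$, for any inverse polynomial $\delta\leq1/8$. The mixed second differences of $\log\widehat N_t$ are at least $-4\delta$. Writing $|\eta|$ for the number of ones in $\eta$, it follows that
\[
\widetilde N_t(\eta)=(1+8\delta)^{\binom{|\eta|}{2}}\,\widehat N_t(\eta)
\]
is log-supermodular. It is within $e^{\pm O(h^2\delta)}$ of $N_t(\eta)$.

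Without errors, the recursion (\ref{message eq}) computes $Z$ at the root. It is linear, with positive coefficients, in the function coming from each child. So the logarithmic errors add over the nodes of the tree. The tree has polynomially many nodes, and we take $\delta$ and the failure probabilities correspondingly small. The statement about sampling follows as in section \ref{background section}. \qed

\begin{cor}
On every proper minor-closed class there is an FPRAS for \#BIS, for the hard-core model on bipartite graphs with arbitrary activities, and for the ferromagnetic Ising model with arbitrary couplings and local fields. There is also one for the number of order ideals of a poset whose cover graph lies in the class.
\end{cor}

For the hard-core model and for order ideals, the edge functions are the ferromagnetic constraints ${\bf 1}[\sigma_u\leq\sigma_v]$.

{\bf Remark.} The degree of the polynomial in Theorem \ref{main theorem} depends on $\mathcal G$, so the theorem does not decide the complexity of \#BIS on general graphs. It would be interesting to know whether the degree can be made independent of the excluded minor.

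\end{document}
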